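\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\A}{\mathbb A_{F,f}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fh}{\mathfrak h}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\br}[1]{[\![#1]\!]}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
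\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[Hecke eigenspaces for quaternionic Shimura varieties]{On the Gelfand-Kirillov dimension of Hecke eigenspaces for quaternionic Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be any quaternion algebra over a totally real field $F$, let $p$ be any prime and let $v|p$. We prove that the Hecke eigenspaces in the mod $p$ cohomology of the Shimura varieties of $B$, with infinite level at $v$, have Gelfand-Kirillov dimension at most $[F_v:\Q_p]$ in every degree. Equality holds in the middle degree for every modular maximal ideal. Nothing is assumed about the signature of $B$ or the residual Galois representation. More generally, we compute the dimension cut out by an arbitrary ideal of the big Hecke algebra. As an application, this algebra is equidimensional of the expected dimension, and is finite over the local pseudo-deformation ring.
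\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime number. Beyond $\GL_2(\Q_p)$, the representations expected in the mod $p$ Langlands and Jacquet-Langlands correspondences are known mainly through the cohomology of Shimura varieties. Their most basic invariant is the Gelfand-Kirillov dimension. Hu and Wang \cite[Thm.~1.1]{HW} showed that it is $1$ for the representations of the quaternion division algebra over $\Q_p$ which come from Shimura curves, provided that $p\geq5$ and that the Galois representation is generic and satisfies the Taylor-Wiles hypotheses. In this paper we remove these hypotheses, allow quaternionic Shimura varieties of any dimension, and replace the maximal ideal by any ideal of the Hecke algebra.

Let $F$ be a totally real field and $B$ a quaternion algebra over $F$, split at exactly $r$ real places. We allow $r=0$ and $B=M_2(F)$. For a compact open subgroup $U$ of $(B\otimes_F\A)^\times$, put
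\[X_U:=B^\times\backslash\big((\mathbb C\setminus\mathbb R)^r\times(B\otimes_F\A)^\times\big)/U.\]
Fix a nonempty set $P$ of places above $p$, for instance a single place, and put
\[B_P:=\prod_{v\in P}B_v,\qquad d:=\sum_{v\in P}[F_v:\Q_p].\]
Fix a level $U^P=\prod_{w\notin P}U_w$. Let $S$ be a finite set of finite places containing those above $p$, those where $B$ ramifies, and those where $U_w$ is not maximal. Let $E/\Q_p$ be a large finite extension with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. The group $B_P^\times$ and the algebra $\TT^S:=\cO[T_w,S_w^{\pm1}:w\notin S]$ act on
\[\pi^i:=\varinjlim_{U_P}H^i(X_{U^PU_P},\F).\]

Let $\tau$ run through the $d$ embeddings $F_v\to E$, $v\in P$. For even integers $k_\tau\geq0$ put $V_k:=\bigotimes_\tau(\mathrm{Sym}^{k_\tau}E^2\otimes\det^{-k_\tau/2})$. A \emph{cuspidal eigensystem} is the character $\lambda:\TT^S\to\overline\Z_p$ of an infinite dimensional discrete automorphic representation contributing to some $H^r(X_{U^PU_P},V_k)$. A maximal ideal of $\TT^S$ is \emph{modular} if it is the kernel of the reduction of such a $\lambda$. Our main result is the following.

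\begin{theorem}\label{thm:1}
Let $\fm$ be a maximal ideal of $\TT^S$.
\begin{enumerate}
\item[(i)] For every $i$, the Gelfand-Kirillov dimension of $\pi^i[\fm]$ is at most $d$.
\item[(ii)] If $\fm$ is modular, the Gelfand-Kirillov dimension of $\pi^r[\fm]$ equals $d$.
\item[(iii)] Assume that $B$ is a division algebra and $d\geq r$. If $\pi^i[\fm]\neq0$ for some $i$, then $\fm$ is modular.
\end{enumerate}
\end{theorem}

The inequality $d\geq r$ holds if $r\leq1$, and also if $P$ contains all places above $p$. The theorem of Hu and Wang falls under the case $r=d=1$, since their representation is the multiplicity space of the residual Galois representation in $\pi^1[\fm]$. We do not determine the exact dimension when $i\neq r$.

The earlier computations concern $r\leq1$. For $F_v=\Q_p$, the locally reducible case is due to Pa\v{s}k\=unas \cite{Pa}. For $F_v$ unramified and under genericity and Taylor-Wiles hypotheses, see \cite{BHHMS} when $B_v$ is split and \cite{DL} when it is not. The closest work is that of Sorgdrager \cite{So1}, \cite[Thm.~5.3.1]{So2}, which builds on \cite{DPS1,DPS2}; see also the account in \cite[\S1]{DLLM}. It allows any $F_v$, for $p>2$, $r\leq1$ and an absolutely irreducible residual representation. It was refined by Zhao \cite{Zh}, who introduced the restriction to a ramified torus. Thus Theorem \ref{thm:1} goes further in allowing $r\geq2$, Eisenstein ideals, and $p=2$. For Hilbert modular varieties, Pan \cite{Pan2} bounds the dimension of the \emph{rational} completed cohomology below the middle degree.

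We deduce (ii) from a statement about all ideals. Fix an open pro-$p$ subgroup $Z_0$ of the centre of $B_P^\times$ and restrict to levels $U_P\supset Z_0$. The \emph{big Hecke algebra} $\TT$ is the closure of the image of $\TT^S$ in $\prod_\lambda\overline\Z_p$, the product being over the cuspidal eigensystems of these levels. Let $N$ be the completed homology of this tower in degree $r$, modulo its torsion over the Iwasawa algebra. Let $T\cong\Z_p^d$ be the subgroup of $\prod_{v\in P}F_v(\sqrt{\varpi_v})^\times\subset B_P^\times$ defined in \S\ref{ss:H}, where $\varpi_v$ is a uniformizer.

\begin{theorem}\label{thm:2}
The algebra $\TT$ acts on $N$, and the following statements hold.
\begin{enumerate}
\item[(i)] $N$ is a finitely generated faithful $\TT\br T$-module.
\item[(ii)] $\TT$ is a finite product of local rings. Each is finite over $\widehat\bigotimes_{v\in P}R_v^{\rm ps}$, where $R_v^{\rm ps}$ is the pseudo-deformation ring of its residual representation at $v$.
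\item[(iii)] For every proper ideal $I$ of $\TT$, the dimension of $N/IN$ over the Iwasawa algebra is $d+\dim\TT/I$.
\item[(iv)] Every irreducible component of $\operatorname{Spec}\TT$ has dimension $1+2d$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:3}
For every $\cO$-algebra homomorphism $\lambda:\TT\to\cO$, the $\lambda$-eigenspace in the completed cohomology of degree $r$ is a Banach representation of Gelfand-Kirillov dimension $d$. In particular it is nonzero.
\end{corollary}

Part (ii) extends to arbitrary $F_v$ a finiteness theorem proved by Pan \cite{Pan1} and Pa\v{s}k\=unas--Tung \cite{PT} using the correspondence for $\GL_2(\Q_p)$. Under Taylor-Wiles hypotheses, compare \cite{AC} for (ii) and \cite{GN} for (iii) and (iv). Part (iv) is the analogue over $F$, with fixed central character, of Emerton's dimension conjecture \cite{Em}; see \cite{OA} for $F=\Q$ and $p=2$. Upper bounds for $\dim\TT$ are usually obtained from the vanishing of adjoint Selmer groups \cite{NT}. Our proof uses neither Selmer groups nor patching.

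The proof has three ingredients. The first is a local criterion, Theorem \ref{thm:local}. Its idea, to read off mod $p$ information from symbols of Casimir operators, is due to Sorgdrager, and the use of $T$ is due to Zhao. We give a full proof, as we need it in a different form and for all $p$. We verify its hypothesis by density of classical forms, as in \cite{DPS2}.

The second is the observation that $\TT\br T$ acts faithfully because any algebraic character of $T$ occurs in $V_k$ for large $k$. This gives the exact dimensions.

The third deals with torsion classes, on which Casimir operators give no information. We use the Goren-Oort stratification at an auxiliary prime $\ell$, following Caraiani and Tamiozzo \cite{CT}. They choose $\ell$ so that the non-ordinary strata do not contribute, which requires a hypothesis on $\fm$. We keep all the strata. As these are affine, they allow us to build the completed homology, Hecke-equivariantly, from subquotients of torsion-free modules.

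The paper is organized as follows. The local results are in \S\ref{sec:local}. In \S\ref{sec:hecke} we study $N$, and in \S\ref{sec:GO} the rest of the completed homology. The results above are proved in \S\ref{sec:GK}.

\subsection{Notation}
We normalize $v_p(p)=1$. We assume that $E$ contains the images of all embeddings of the quadratic extensions of the $F_v$, $v\in P$. We enlarge $E$ freely, so that the maximal ideals under consideration have residue field $\F$.

In \S\ref{ss:H} we fix a uniform pro-$p$ group $H$ of dimension $3d$. Put $H_n:=H^{p^n}$ and $\Lambda:=\cO\br H$. Unless otherwise stated, $\Lambda$-modules are finitely generated, and ``torsion'' refers to $\Lambda$. A torsion-free module embeds in a free one. We put
\[\dim M:=3d+1-\min\{j:\Ext^j_\Lambda(M,\Lambda)\neq0\}.\]
The Gelfand-Kirillov dimension of an admissible smooth $\F$-representation of $B_P^\times/Z_0$ is the dimension of its Pontryagin dual. That of a Banach representation is the one of its unit ball modulo $\varpi$. We use the following standard facts (see \cite{Ve}, \cite[Appendix]{GN}, \cite[Prop.~2.18]{EP}).
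\begin{enumerate}
\item[(D1)] $\dim M=\max(\dim M',\dim M/M')$ for $M'\subset M$.
\item[(D2)] If $\varpi M=0$, then $\dim M$ is the Krull dimension of $\gr M$ for a good filtration, and $\dim_\F M_{H_n}$ has order of growth $p^{n\dim M}$.
\item[(D3)] If $x$ is a topologically nilpotent endomorphism of $M$, then $\dim M/xM\geq\dim M-1$, with equality if $x$ is injective.
\end{enumerate}

\section{The $p$-adic Lie group $B_P^\times$}\label{sec:local}

\subsection{A uniform subgroup}\label{ss:H}
For $v\in P$, choose a basis $1,\qi,\qj,\qk$ of $B_v$ with
\[\qi^2=\varpi_v,\qquad\qj^2=u_v\in\cO_{F_v}^\times,\qquad\qk=\qi\qj=-\qj\qi.\]
Here $u_v=1$ if $B_v$ is split, and otherwise $F_v(\sqrt{u_v})$ is the unramified quadratic extension. Let $\mathfrak g\subset B_P$ be the Lie algebra of trace zero elements. For $Y\in\{\qi,\qj,\qk\}$ and $\tau:F_v\to E$, let $Y_\tau$ be the $\tau$-component of $Y$ in $\mathfrak g\otimes_{\Q_p}E\cong\prod_\tau\mathfrak{sl}_2(E)$. The element
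\[z_\tau:=\tau(u_v)\qi_\tau^2+\tau(\varpi_v)\qj_\tau^2-\qk_\tau^2\]
of the enveloping algebra is a Casimir operator of the $\tau$-factor. It acts on $V_k$ by
\begin{equation}\label{eq:eigen}
\tau(u_v\varpi_v)\big((k_\tau+1)^2-1\big).
\end{equation}

Let $e_v$ be the ramification index of $F_v$. Let $\alpha$ run through a $\Z_p$-basis of the integers of the maximal unramified subfield of $F_v$. The elements $\beta=\alpha\varpi_v^j$, $0\leq j<e_v$, form a $\Q_p$-basis of $F_v$; let $(\beta^*)$ be the dual basis for the trace. For a large integer $a$, put $\xi_{\beta,Y}:=p^a\beta^*Y\in\mathfrak g$. Then
\begin{equation}\label{eq:Y}
p^aY_\tau=\sum_\beta\tau(\beta)\,\xi_{\beta,Y}.
\end{equation}
Choose $c_0\in\Q$ with $\frac p{p-1}-\frac1{2e_v}<c_0<\frac p{p-1}$ for all $v\in P$, and define weights
\[\omega_{\beta,\qi}=\omega_{\beta,\qk}:=c_0-\frac j{e_v},\qquad\omega_{\beta,\qj}:=c_0-\frac j{e_v}-\frac1{2e_v}.\]
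They lie strictly between $\frac1{p-1}$ and $\frac p{p-1}$. Letting $v$ vary, we number these vectors and weights as $\xi_i$, $\omega_i$ ($1\leq i\leq3d$), with those for $Y=\qi$ coming first.

Take $a$ so large that $\fh:=\bigoplus\Z_p\xi_i$ satisfies $[\fh,\fh]\subset p^4\fh$, and that $H:=\exp\fh$ is a uniform subgroup of $B_P^\times$ meeting the centre trivially. Put $g_i:=\exp\xi_i$, and let $T\cong\Z_p^d$ be the closed subgroup generated by $g_1,\dots,g_d$.

By the Campbell-Hausdorff formula, $\log(\exp\xi\exp\xi')\equiv\xi+\xi'$ modulo $p^{n+n'+3}\fh$ for $\xi\in p^n\fh$ and $\xi'\in p^{n'}\fh$. It follows that $\exp(\sum c_i\xi_i)\mapsto\min_i(v_p(c_i)+\omega_i)$ is a $p$-valuation on $H$, with ordered basis $(g_i)$.

\subsection{The graded algebras}\label{ss:gr}
Put $b_i:=g_i-1$. The elements of $\Lambda$ are the series $\sum c_\gamma b^\gamma$ in ordered monomials. For $m\geq0$ put
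\[\nu_m\Big(\sum c_\gamma b^\gamma\Big):=\min_\gamma\Big(v_p(c_\gamma)+p^{-m}\sum_i\omega_i\gamma_i\Big).\]
This defines a submultiplicative norm \cite[Prop.~4.2]{ST}, with discrete value group. Let $D_m$ be the completion of $\Lambda[1/p]$. Then $\varprojlim D_m$ is the distribution algebra $D(H,E)$, in which $\xi_i=\log(1+b_i)$ and the $z_\tau$ are central.

Commutators in $H$ are $p^3$-th powers, so
\[\nu_m(b_ib_j-b_jb_i)\geq\min\big(1,\ p^{3-m}\min_l\omega_l\big).\]
For large $m$ this exceeds $\nu_m(b_i)+\nu_m(b_j)$. We only consider such $m$. Writing $\epsilon$ for the symbol of $\varpi$, we get
\[\gr D_m=\F[\epsilon^{\pm1}][b_1,\dots,b_{3d}].\]
Thus $D_m$ is a noetherian domain, and its finitely generated modules are Banach spaces. Likewise, giving $b_i$ the degree $\omega_i$ defines a filtration on $\F\br H$ with graded ring $\F[b_1,\dots,b_{3d}]$.

\begin{lemma}\label{lem:gr}
(i) Let $M$ be a $\Lambda$-module without $\varpi$-torsion. There is a good filtration on $M/\varpi M$ such that, for all large $m$, the module $D_m\otimes_\Lambda M$ has a filtration with graded module $\gr(M/\varpi M)[\epsilon^{\pm1}]$.

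(ii) A given short exact sequence of $\Lambda$-modules remains exact after tensoring with $D_m$, for all large $m$.
\end{lemma}

\begin{proof}
Choose a filtered free resolution $\overline L_2\to\overline L_1\to\overline L_0\to M/\varpi M\to0$ whose graded complex is exact. As $M$ is $\cO$-flat, it lifts to an exact sequence $L_2\to L_1\to L_0\to M\to0$ with $L_i$ free. Filter $D_m\otimes L_i$ by multiplying the degrees of the basis vectors by $p^{-m}$.

For large $m$, all differences of these degrees are smaller than $v_p(\varpi)$. The terms divisible by $\varpi$ in the matrices of the differentials then do not contribute to the graded complex. So this complex is $(\gr\overline L_\bullet)[\epsilon^{\pm1}]$, which is exact in degree $1$. Hence the last differential is strict, which gives (i). By completeness $D_m\otimes L_\bullet$ is also exact in degree $1$, that is, $\Tor_1^\Lambda(D_m,M)=0$. Since $\varpi$ is invertible in $D_m$, the same vanishing holds for any $\Lambda$-module, which gives (ii).
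\end{proof}

This subsection applies equally to $H\times\Z_p^s$, the new variables having weight $c_0$.

\subsection{A criterion for finiteness}
Let $\mathcal A_s$ be the ring of analytic functions on the open unit polydisc of dimension $s$ over $E$. Let $M$ be a $\Lambda$-module and $x=(x_1,\dots,x_s)$ a family of commuting topologically nilpotent endomorphisms of $M$. A power of each $x_i$ has norm $<1$ on $D_m\otimes M$, so $\mathcal A_s$ acts on this space.

\begin{definition}
We say $(M,x)$ is \emph{Casimir-finite} if, for every $\tau$, there is a monic polynomial $f_\tau\in\mathcal A_s[Z]$ such that $f_\tau(z_\tau)$ kills $D_m\otimes M$ for all large $m$.
\end{definition}

\begin{lemma}\label{lem:stable}
Casimir-finiteness is preserved by enlarging $x$, and by $x$-equivariant subquotients and extensions. If $M$ is torsion-free and has an $x$-stable Casimir-finite submodule $K$ with $M/K$ torsion, then $M$ is Casimir-finite.
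\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{lem:gr}(ii). For the second, let $y\in M$ and choose $0\neq\mu\in\Lambda$ with $\mu y\in K$. Then $\mu$ kills $f_\tau(z_\tau)(1\otimes y)$. For large $m$ the module $D_m\otimes M$ embeds in a free module over the domain $D_m$, so this element is zero.
\end{proof}

\begin{theorem}\label{thm:local}
Assume that $(M,x)$ is Casimir-finite and that $M$ has no $\varpi$-torsion. Put $\overline M:=M/(\varpi,x)M$. Then $\gr\overline M$ is finite over $\F[b_1,\dots,b_d]$. In particular $\overline M$ is finite over $\F\br T$, and $\dim\overline M\leq d$.
\end{theorem}

\begin{proof}
We first modify $M$ so that the coefficients of $f_\tau$ become bounded. Let $I=(x_1,\dots,x_s)\subset\Lambda[x]$. By the Artin-Rees lemma there is $c\geq1$ with
\begin{equation}\label{eq:AR}
\varpi M\cap I^{ch}M\subset\varpi I^{c(h-1)+1}M\qquad(h\geq1).
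\end{equation}
Let $y_i$ act on $M[1/p]$ as $x_i^c/\varpi$, and let $M^\flat$ be the $\Lambda[x,y]$-submodule generated by $M$. We claim that $M\cap\sum y_iM^\flat\subset IM$. An element of this intersection can be written $\sum_{j=0}^h\varpi^{-j}n_j$ with $n_0\in IM$ and $n_j\in I^{cj}M$. If $h\geq1$ then $n_h\in\varpi M$, so \eqref{eq:AR} allows us to decrease $h$. This proves the claim, and hence $M^\flat/(x,y)M^\flat=M/IM$.

Let $M'$ be the $(x,y)$-adic completion of $M^\flat$. It is finitely generated over $\Lambda':=\Lambda\br{x,y}$ and has no $\varpi$-torsion, and $M'/(\varpi,x,y)M'=\overline M$. Let $D'_m$ be the algebras attached to $\Lambda'$ in \S\ref{ss:gr}. The map $D_m\otimes M\to D'_m\otimes M'$ is continuous and commutes with $x$, and its image generates the target. So the central element $f_\tau(z_\tau)\in D'_m$ kills $D'_m\otimes M'$ for large $m$.

In the coefficients of $f_\tau$, replace each monomial $x^{\gamma'+c\gamma}$, where $0\leq\gamma'_i<c$, by $\varpi^{|\gamma|}x^{\gamma'}y^\gamma$. This does not change the action on $D'_m\otimes M'$. The original series converge at radius $|\varpi|^{1/c}$, so we obtain a monic polynomial $f'_\tau$ over $\cO\br{x,y}[1/p]$. In particular, $\nu_m$ is bounded below on its coefficients, uniformly in $m$.

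Next we compute symbols. Since $\frac1{p-1}<\omega_i<\frac p{p-1}$, the series $\log(1+b_i)$ has a unique term of least valuation, namely $\pm p^{-m}b_i^{p^m}$. Define
\[A_{\tau,Y}(t):=\sum_{0\leq j<e_v}\Big(\sum_\alpha\overline{\tau(\alpha)}\,b_{\alpha\varpi_v^j,Y}^{\,p^m}\Big)t^j.\]
By \eqref{eq:Y} and the choice of weights, $p^{2a+2m}z_\tau$ has valuation $2c_0$, and its symbol is obtained from
\begin{equation}\label{eq:symbol}
\overline{\tau(u_v)}\,A_{\tau,\qi}(t)^2+t\,A_{\tau,\qj}(t)^2-A_{\tau,\qk}(t)^2
\end{equation}
by substituting for $t$ the symbol of $\tau(\varpi_v)$. The latter is a nonzero multiple of a positive power of $\epsilon$. As $\nu_m(z_\tau)\to-\infty$, for large $m$ the symbol of $f'_\tau(z_\tau)$ is a power of that of $z_\tau$.

Fix such an $m$, large enough for Lemma \ref{lem:gr}(i) to apply to $M'$. This symbol then kills $\gr(M'/\varpi M')[\epsilon^{\pm1}]$, and so also its quotient $(\gr\overline M)[\epsilon^{\pm1}]$. Therefore \eqref{eq:symbol} is the zero polynomial in $t$ at every $\overline\F$-point of the support of $\gr\overline M$.

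Consider such a point with $b_1=\dots=b_d=0$. There $A_{\tau,\qi}=0$, so $tA_{\tau,\qj}^2=A_{\tau,\qk}^2$. Comparing the parities of the degrees gives $A_{\tau,\qj}=A_{\tau,\qk}=0$. This holds for every $\tau$, and the embeddings of a finite field are linearly independent, so all the $b_i$ vanish. We conclude by the graded Nakayama lemma and (D2).
\end{proof}

\subsection{Locally algebraic representations and faithfulness}
Let $\psi$ be a matrix coefficient of a highest weight vector of $V_{(2,\dots,2)}$, with $\psi(1)=1$. Then $\psi^j$ is a matrix coefficient of $V_{(2j,\dots,2j)}$. We take the integer $a$ of \S\ref{ss:H} so large that $\psi\circ\exp-1$ is given on $\fh$ by a restricted power series with coefficients in $\varpi\cO$. Then $\psi^{p^j}\to1$ in the space of analytic functions on $H$.

\begin{lemma}\label{lem:dense}
Fix $k_0$, and let $k$ run through the weights with all $k_\tau\geq k_0$.

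(i) An element of $\Lambda$ which kills every $V_k$ is zero.

(ii) An element of $D(H,E)$ which kills every $V_k\otimes E[H/H_n]$ is zero.
\end{lemma}

\begin{proof}
Let $\phi$ be a regular function on $\prod_\tau\mathrm{PGL}_2$. By the Clebsch-Gordan formula, for large $j$ the function $\phi\psi^{p^j}$ is a sum of matrix coefficients of the allowed $V_k$. Letting $j\to\infty$, we see that the element in (i) kills $\phi$, and that the element in (ii) kills the product of $\phi$ with any locally constant function. Regular functions are dense in the continuous functions on $H$. They contain local coordinates at every point, so locally regular functions are dense in the locally analytic ones.
\end{proof}

\begin{proposition}\label{prop:faithful}
Let $M$ be a torsion-free $\Lambda$-module and $R$ a closed commutative $\cO$-subalgebra of $\End_\Lambda(M)$. Then $R\br T$ acts faithfully on $M$.
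\end{proposition}

\begin{proof}
Suppose $\theta\in R\br T$ kills $M$. Let $\chi$ be an algebraic character of the maximal torus of $\prod_\tau\mathrm{PGL}_2$ containing the image of $T$, and let $\theta(\chi)\in R$ be the value of $\theta$ at $\chi$. If all $k_\tau$ are large, there is a nonzero $T$-equivariant map $l:V_k\to\chi$. For $\varphi\in\Hom_\Lambda(M,V_k)$ and $y\in M$ we have
\[l\big(\varphi(\theta(\chi)y)\big)=l\big(\varphi(\theta y)\big)=0.\]
So the image of $\varphi\circ\theta(\chi)$ spans a proper subrepresentation of the irreducible representation $V_k$, and is zero. Embedding $M$ in a free module and using Lemma \ref{lem:dense}(i), we get $\theta(\chi)=0$.

The characters $\chi$ span a dense subspace of the continuous functions on $T$. As $R$ is compact and $\cO$-flat, it is a product of copies of $\cO$ as a module. Hence $\theta=0$.
\end{proof}

\section{Automorphic forms and big Hecke algebras}\label{sec:hecke}

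\subsection{Hecke modules}
A \emph{Hecke module} is a $\Lambda$-module $M$ with a commuting action of $\TT^S$. Let $\TT(M)$ be the closure of the image of $\TT^S$ in the profinite ring $\End_\Lambda(M)$. The cosocle of $M$ is finite, so $\TT(M)$ is a finite product of local rings, and $M=\bigoplus_\fm M_\fm$.

We call $M$ \emph{small} if $\dim M/\fm M\leq d$ for all $\fm$. We call it \emph{Casimir-finite} if each $(M_\fm,x)$ is, for some finite family $x$ in $\fm\subset\TT^S$.

\begin{lemma}\label{lem:serre}
(i) If $M'\subset M$ are Hecke modules, then $\dim M'/\fm M'\leq\dim M/\fm M$. Hence small Hecke modules form a Serre subcategory.

(ii) Casimir-finite Hecke modules form a Serre subcategory. Those without $\varpi$-torsion are small.
\end{lemma}

\begin{proof}
Choose a finite family $x$ in $\fm$ with $\fm M=(x)M$. By the Artin-Rees lemma over $\Lambda[x]$, the module $M'/\fm M'$ is a subquotient of some $M/(x)^cM$. This gives (i). Part (ii) follows from Lemma \ref{lem:stable} and Theorem \ref{thm:local}.
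\end{proof}

\subsection{Completed homology}\label{ss:homology}
Put $U_n:=U^PZ_0H_n$ and $X_n:=X_{U_n}$. As $H$ is torsion-free, the corresponding arithmetic groups are torsion-free modulo the centre. So $X_n\to X_0$ is an unramified cover with group $H/H_n$. Define
\[M_i:=\big(\varinjlim_nH^i(X_n,E/\cO)\big)^\vee,\qquad M_i^\BM:=\big(\varinjlim_nH^i_c(X_n,E/\cO)\big)^\vee,\]
and let $N$ be the torsion-free quotient of $M_r$.

We recall the standard complex computing these modules (cf.~\cite{CE}, \cite[\S2]{GN}). The dual of a minimal injective resolution of $\varinjlim R\Gamma(X_n,E/\cO)$ is a complex $C$ of free $\Lambda$-modules such that
\[H_i(C)=M_i,\qquad\operatorname{rank}C_i=\dim_\F H^i(X_0,\F).\]
The algebra $\TT^S$ acts on $C$ in the derived category. For a finite dimensional continuous representation $V$ of $H$ we have $H^i(X_0,V)=\Hom(C,V[i])$. The same construction applies with support conditions, and to \'etale covers in characteristic $\ell\neq p$. In particular we have a morphism $C\to C^\BM$.

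If $B$ is a division algebra, then $C=C^\BM$. Otherwise there is an exact sequence
\begin{equation}\label{eq:boundary}
M_i^\partial\to M_i\to M_i^\BM\to M_{i-1}^\partial,
\end{equation}
where $M_i^\partial$ is the completed homology of the Borel-Serre boundary.

\begin{lemma}\label{lem:boundary}
The Hecke modules $M_i^\partial$ are torsion and small.
\end{lemma}

\begin{proof}
By (D3) and Lemma \ref{lem:serre}(i), it suffices to show that $\sigma:=\varinjlim H^i(\partial X_n,\F)$ has dimension at most $2d$, and that $\sigma[\fm]$ has dimension at most $d$.

Let $\mathbf B$ be the upper Borel subgroup and $\mathbf N$ its unipotent radical. The components of $\partial X_n$ are indexed by the set of cusps
\[\mathbf B(F)_+\mathbf N(\A)\backslash\GL_2(\A)/U_n.\]
They are aspherical with poly-$\Z$ fundamental groups of fixed rank, so their mod $p$ Betti numbers are uniformly bounded. There are $O(p^{2nd})$ cusps, and they form $O(p^{nd})$ orbits under left translation by the diagonal adelic torus. An $H_n$-invariant class of deeper level is determined by its restriction to one cusp above each cusp of $X_n$. With (D2) this gives the first bound.

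For $w\notin S$ put $t_w:=\mathrm{diag}(\varpi_w,1)$ and $t'_w:=\mathrm{diag}(1,\varpi_w)$. The restriction of $T_wf$ to a cusp $c$ is a sum of two terms. One depends only on $f|_{t_wc}$. The other is the pullback of $f|_{t'_wc}$ along a cover of degree prime to $p$, and this pullback is injective. The centre acts by scalars on a class $f$ killed by $\fm$. So if such a class vanishes at $c$ and $t_wc$, it vanishes at $t_w^{-1}c$, and hence on the whole finite orbit $t_w^\Z c$.

The matrices $\mathrm{diag}(*,1)$ act on the cusps of all the $X_n$ through a ray class group of conductor $\mathfrak np^\infty$. This group is topologically generated by finitely many $t_{w_1},\dots,t_{w_h}$ with $w_j\notin S$. On each torus orbit, $f$ is therefore determined by its restriction to $2^h$ cusps. Thus $\dim_\F\sigma[\fm]^{H_n}=O(p^{nd})$.
\end{proof}

\subsection{Galois representations}
We use the following known results.
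\begin{enumerate}
\item[(G1)] If $k\neq0$, then $\TT^S$ acts semisimply on the image $H^r_!(X_n,V_k)$ of $H^r_c$ in $H^r$, through cuspidal eigensystems. This is Matsushima's formula, and \cite{Ha} when $B=M_2(F)$.
\item[(G2)] To a cuspidal eigensystem $\lambda$ of weight $k$ is attached $\rho_\lambda:G_F\to\GL_2(\overline\Q_p)$, unramified outside $S$, such that $\rho_\lambda(\Frob_w)$ has trace $\lambda(T_w)$ and determinant $q_w\lambda(S_w)$ for $w\notin S$. Here $q_w$ is the norm of $w$. Local-global compatibility holds at the places prime to $p$, and the two $\tau$-Hodge-Tate weights differ by $k_\tau+1$. This follows from the Jacquet-Langlands correspondence and \cite{Ca,Ta,Sk}.
\item[(G3)] The deformation ring $R_v^{\rm ps}$ of a continuous two-dimensional determinant of $G_{F_v}$ over $\F$ is noetherian \cite[Prop.~3.7]{Ch}. For each $\tau:F_v\to E$, there is an analytic function on its rigid generic fibre whose value at each point is the square of the difference of the $\tau$-Sen weights of the corresponding semisimple representation. This is the case of $\GL_2$ of the main result of \cite{PQ}.
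\end{enumerate}

\begin{proposition}\label{prop:N}
(i) Let $\mathcal E$ be the set of cuspidal eigensystems which extend continuously to $\TT(N)$. Then $\TT(N)\to\prod_{\lambda\in\mathcal E}\overline\Z_p$ is injective. There is a continuous determinant of $G_F$ over $\TT(N)$ which specializes to that of $\rho_\lambda$ for each $\lambda\in\mathcal E$.

(ii) Let $R_P:=\widehat\bigotimes_{v\in P}R_v^{\rm ps}\to\TT(N)_\fm$ be the resulting map, and choose a surjection $\cO\br{x_1,\dots,x_s}\to R_P$. Then $(N_\fm,x)$ is Casimir-finite.
\end{proposition}

\begin{proof}
Let $Q$ be the skew field of fractions of $\Lambda$. By flatness of $Q$ and Lemma \ref{lem:boundary},
\[\Hom(C^\BM,\Lambda[r])\otimes_\Lambda Q=\Hom_\Lambda(N,Q).\]
So some morphism $C^\BM\to\Lambda^h[r]$ induces an injection $\iota:N\to\Lambda^h$. Let $V=V_k\otimes E[H/H_n]$ with $k\neq0$, and let $\varphi\in\Hom_\Lambda(\Lambda^h,V)$. Then $\varphi\iota$ lies in the image of the Hecke-equivariant map
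\[H^r_!(X_n,V_k)=H^r_!(X_0,V)\to\Hom_\Lambda(M_r,V).\]
By (G1), after extending scalars we can write $\varphi\iota=\sum\varphi_\lambda$, where the $\varphi_\lambda$ are eigenvectors in $\Hom_\Lambda(N,V)$ and the $\lambda\in\mathcal E$ have weight $k$.

An element of $\TT(N)$ killed by all $\lambda\in\mathcal E$ kills every $\varphi\iota$, so it is zero by Lemma \ref{lem:dense}. Thus $\TT(N)$ is a compact subring of the product which contains the traces and determinants of Frobenius elements. Chebotarev's theorem now gives the determinant \cite[Example~2.32]{Ch}.

The generic fibre of $R_P$ is closed in the open polydisc, which is a Stein space, so its analytic functions extend to the polydisc. By (G2) and (G3), there is $\zeta_\tau\in\mathcal A_s$ whose value at $\lambda(x)$ is the scalar \eqref{eq:eigen}, for every $\lambda\in\mathcal E$ of weight $k$ belonging to $\fm$. For $y\in N_\fm$ put
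\[\mu:=\iota\big((z_\tau-\zeta_\tau(x))(1\otimes y)\big)\in\varprojlim D_m^h=D(H,E)^h.\]
Each $V$ as above is a $D_m$-module for large $m$, and
\[\varphi(\mu)=\sum_\lambda\big(z_\tau-\zeta_\tau(\lambda(x))\big)\varphi_\lambda(y)=0.\]
Lemma \ref{lem:dense}(ii) gives $\mu=0$. By Lemma \ref{lem:gr}(ii), $z_\tau-\zeta_\tau(x)$ kills $D_m\otimes N_\fm$ for large $m$.
\end{proof}

\subsection{The structure of $N$}

\begin{theorem}\label{thm:N}
The four statements of Theorem \ref{thm:2} hold with $\TT(N)$ in place of $\TT$. The Hecke module $N$ is Casimir-finite. For every Hecke subquotient $L$ of $N$, $\dim L$ is the Krull dimension of $L$ over $\TT(N)\br T$.
\end{theorem}

\begin{proof}
We may replace $N$ by $N_\fm$. Write $R:=\TT(N)$. By Proposition \ref{prop:N}(ii), Theorem \ref{thm:local} and Nakayama's lemma, $N$ is finite over $R_P\br T$. By Proposition \ref{prop:faithful}, $R\br T$ embeds in $\End_{R_P\br T}(N)$, so it is finite over $R_P\br T$. Dividing by the augmentation ideal of $T$, we see that $R$ is finite over $R_P$. This proves (i) and (ii).

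In particular $R$ is noetherian. So $R$ is a quotient of $\cO\br{x'}$ for a finite family $x'$ in $\fm\subset\TT^S$. Writing the $x_i$ as power series in $x'$ shows that $N$ is a Casimir-finite Hecke module.

We prove the assertion on $L$ by induction on $\dim R/\mathrm{Ann}_R(L)$. Since $R$ and $L$ are noetherian, $L$ has a finite filtration by Hecke submodules such that each graded piece is a torsion-free $R/\fp$-module for some prime $\fp$. By (D1) we may assume that $L$ is such a piece. If $\fp$ is not maximal, choose a non-unit $y\in R\setminus\fp$. Passing to $L/yL$ lowers both dimensions by one, by (D3), and we conclude by induction.

If $\fp$ is maximal, write $L$ as a quotient of a Hecke submodule of $N$, and apply Theorem \ref{thm:local} to that submodule. We find that $\gr L$ is finite over $\gr\F\br T$. So the filtration of $L$ is also good over $\F\br T$, and both dimensions equal that of $\gr L$.

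By (i), the support of $N/IN$ is $\operatorname{Spec}(R/I)\br T$, and (iii) follows. Finally, a minimal prime $\fp$ of $R$ is the annihilator of some $y\in R$. The module $yN$ is nonzero and torsion-free, so it has dimension $3d+1$. It is faithful over $(R/\fp)\br T$ by Proposition \ref{prop:faithful}. Hence $\dim R/\fp+d=3d+1$, which is (iv).
\end{proof}

\section{Goren-Oort strata}\label{sec:GO}

\subsection{Results of Tian and Xiao}
Call an odd prime $\ell$ \emph{good} if it splits completely in $F$ and lies under no place of $S$. Fix such a prime. An isomorphism $\mathbb C\cong\overline\Q_\ell$ matches the $r$ split real places of $B$ with a set $\Sigma$ of places above $\ell$. For $I\subset\Sigma$, let $B_I$ be the quaternion algebra obtained from $B$ by adding ramification at the places of $I$ and at the matching real places. We give $B_I$ the same level as $B$ away from $\ell$, and maximal level at $\ell$.

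\begin{theorem}\label{thm:TX}
Assume that the level away from $\ell$ is sufficiently small. The Shimura variety of $B$ has a smooth model over $W(\overline\F_\ell)$, with finite \'etale transition maps and Hecke correspondences away from $\ell$. Its special fibre $Y$ contains smooth proper Hecke-stable divisors $Y_w$, $w\in\Sigma$, with normal crossings. Put
\[Y_I:=\bigcap_{w\in I}Y_w,\qquad Y_I^\circ:=Y_I\setminus\bigcup_{w\notin I}Y_w.\]
\begin{enumerate}
\item[(i)] For $I\neq\emptyset$, the variety $Y_I$ is isomorphic to the special fibre of a smooth projective model of the Shimura variety of $B_I$, compatibly with the adelic action away from $\ell$.
\item[(ii)] $Y_I^\circ$ is affine, unless $B=M_2(F)$ and $I=\emptyset$. In that case its union with the cusps of the minimal compactification is affine.
\end{enumerate}
\end{theorem}

\begin{proof}
The models and divisors are constructed in \cite[\S\S3--4]{TX}, and (i) is the totally split case of \cite[Thm.~5.2]{TX}. For $F=\Q$ it is the classical description of supersingular points. By construction, up to finite \'etale covers, the connected components of $Y$ are those of a PEL Shimura variety, and the $Y_I^\circ$ are the Ekedahl-Oort strata. These, extended to the minimal compactification, are affine by \cite[Thm.~C]{Bo} or \cite[Cor.~I.2.4, Cor.~I.2.6]{GK}.
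\end{proof}

The cohomology of $Y$, with or without compact support, agrees with that of the complex variety. This is smooth proper base change, applied to a toroidal compactification \cite{Ra} when $B=M_2(F)$.

The smallness assumption is harmless. Indeed, a finite $p$-group acting on a smooth $W(\overline\F_\ell)$-scheme has smooth fixed loci, so it acts freely if it does so on the generic fibre. Choose a sufficiently small normal open subgroup $U'\subset U_0$, maximal at $\ell$, and a Sylow $p$-subgroup of $U_0/U'$. The latter contains the image of $Z_0H$. Passing to quotients, we see that Theorem \ref{thm:TX} applies to the tower $(X_n)$ once $U^P$ is replaced by a subgroup of index prime to $p$. The original completed homology is a direct summand of the new one. We make this replacement, and we enlarge $S$ accordingly to a set $S_\ell$ containing the places above $\ell$. In the rest of this section, Hecke modules are modules over $\TT^{S_\ell}$.

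\subsection{D\'evissage}
Let $N_I$ be the module $N$ attached to $B_I$, and put $N^{\rm new}:=\bigoplus_{I\neq\emptyset}N_I$.

\begin{definition}
A Hecke module $M$ is \emph{$\ell$-new} if the kernel of the surjection $\TT(M\oplus N^{\rm new})\to\TT(N^{\rm new})$ is nilpotent.
\end{definition}

These modules form a Serre subcategory, and remain $\ell$-new if $S_\ell$ is enlarged. If $K\subset M$ with $M$ torsion-free and $M/K$ torsion, then an endomorphism of $M$ which kills $K$ is zero. So in this case $M$ is $\ell$-new if $K$ is.

\begin{lemma}\label{lem:new}
Let $M$ be $\ell$-new, and let $\lambda$ be a continuous homomorphism from $\TT(M)$ to a profinite domain $A$. There is a continuous determinant of $G_F$ over $A$, unramified outside $S_\ell$, whose trace $t$ and determinant $\delta$ take the values $\lambda(T_w)$ and $q_w\lambda(S_w)$ at $\Frob_w$ for $w\notin S_\ell$. Moreover, for some $w|\ell$ and any Frobenius lift at $w$,
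\begin{equation}\label{eq:new}
\ell\,t(\Frob_w)^2=(1+\ell)^2\,\delta(\Frob_w).
\end{equation}
In particular, no cuspidal eigensystem of level $U^P$ for $B$ extends continuously to $\TT(M)$.
\end{lemma}

\begin{proof}
As $A$ is a domain, $\lambda$ factors through $\TT(N_I)$ for some $I\neq\emptyset$. Apply Proposition \ref{prop:N}(i) to $B_I$. At $w\in I$, the automorphic representations involved correspond to unramified twists of the Steinberg representation. So \eqref{eq:new} holds by (G2). On the other hand, a cuspidal eigensystem for $B$ is unramified and generic at each $w|\ell$. The ratio of its Satake parameters is then different from $\ell^{\pm1}$, so \eqref{eq:new} fails for it.
\end{proof}

\begin{proposition}\label{prop:devissage}
The following Hecke modules are small and $\ell$-new: $M_i$ for $i<r$, $M_i^\BM$ for $i>r$, and the torsion submodule of $M_r^\BM$.
\end{proposition}

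\begin{proof}
Let $\mathcal K$ be the Serre subcategory of Hecke modules which are small, Casimir-finite and $\ell$-new. Write $M_i(Y_I)$ and $M_i^\BM(Y_I)$ for the completed homology of the tower $(Y_{I,n})$, and put $e:=r-|I|$. We prove by descending induction on $I$ that $\mathcal K$ contains $M_i(Y_I)$ for $i<e$, $M_i^\BM(Y_I)$ for $i>e$, and the torsion submodule of $M_e^\BM(Y_I)$. The case $I=\emptyset$ is the proposition.

If $J\neq\emptyset$, then $Y_J$ is proper, and the torsion-free quotient of its middle completed homology is $N_J$. This module lies in $\mathcal K$ by Theorem \ref{thm:N} and Lemma \ref{lem:serre}(ii). So the induction hypothesis gives $M_i(Y_J)\in\mathcal K$ for all $i$ and all $J\supsetneq I$.

Let $j:Y_I^\circ\to Y_I$ be the inclusion, and put
\[L_i:=\big(\varinjlim_nH^i_c(Y_{I,n},Rj_*(E/\cO))\big)^\vee,\qquad L'_i:=\big(\varinjlim_nH^i(Y_{I,n},j_!(E/\cO))\big)^\vee.\]
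The complement of $Y_I^\circ$ is a normal crossings divisor. Hence the cones of $E/\cO\to Rj_*(E/\cO)$ and of $j_!(E/\cO)\to E/\cO$ are built from shifts of constant sheaves on the $Y_J$, $J\supsetneq I$, compatibly with the Hecke correspondences. So the maps
\[L_i\to M_i^\BM(Y_I),\qquad M_i(Y_I)\to L'_i\]
have kernels and cokernels in $\mathcal K$.

The group $H^i_c(Y_{I,0},Rj_*\F)$ is the cohomology of a constructible sheaf on the affine variety of Theorem \ref{thm:TX}(ii), namely of $\F$ extended by zero to the cusps, if there are any. It vanishes for $i>e$ by Artin's theorem. By Poincar\'e duality, $H^i(Y_{I,0},j_!\F)=0$ for $i<e$. Using the complexes of \S\ref{ss:homology}, we deduce that $L_i=0$ for $i>e$, that $L'_i=0$ for $i<e$, and that $L_e$ is a submodule of a free module. This settles the degrees $i\neq e$.

Let $K\in\mathcal K$ be the kernel of $L_e\to M_e^\BM(Y_I)$, and let $K'\subset L_e$ be the preimage of the torsion submodule. Then $K'$ is torsion-free and $K'/K$ is torsion. So $K'$ is $\ell$-new, and it is Casimir-finite by Lemma \ref{lem:stable}. It is then small by Lemma \ref{lem:serre}(ii). The torsion submodule of $M_e^\BM(Y_I)$ is an extension of a submodule of the cokernel by $K'/K$, so it lies in $\mathcal K$.
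\end{proof}

\begin{corollary}\label{cor:small}
All the $M_i$ are small.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:boundary}, the torsion-free quotient of $M_r^\BM$ contains $N$ with torsion cokernel. It is therefore small, by Theorem \ref{thm:N} and Lemmas \ref{lem:stable} and \ref{lem:serre}. Thus $M_i^\BM$ is small for $i\geq r$, and we conclude by \eqref{eq:boundary} and Lemma \ref{lem:boundary}.
\end{proof}

Both results pass to direct summands, so they hold at the original level. Smallness for $\TT^{S_\ell}$ implies smallness for $\TT^S$.

\section{The Gelfand-Kirillov dimension of $\pi^i[\fm]$}\label{sec:GK}

We return to the original $U^P$ and $S$.

\subsection{The big Hecke algebra}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Theorem \ref{thm:N} it suffices to show that $\TT=\TT(N)$. By Proposition \ref{prop:N}(i), this amounts to showing that every cuspidal eigensystem $\lambda$ of the tower lies in $\mathcal E$.

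After enlarging $E$, choose a $\lambda$-eigenclass in $H^r_!(X_0,V)$, where $V=V_k\otimes E[H/H_n]$. Consider the spectral sequence
\[\Ext^j_\Lambda(M_i,V)\Rightarrow H^{i+j}(X_0,V).\]
By Proposition \ref{prop:devissage} and Lemma \ref{lem:new}, $\lambda$ does not occur in the terms with $i<r$. So our class gives a nonzero eigenvector $\varphi\in\Hom_\Lambda(M_r,V)$. As the class is interior, $\varphi$ factors through the image of $M_r$ in $M_r^\BM$. The torsion submodule of $M_r^\BM$ is $\ell$-new, so by Lemma \ref{lem:new} again $\varphi$ kills the torsion of $M_r$. Thus $\varphi\in\Hom_\Lambda(N,V)$, and $\lambda\in\mathcal E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
The unit ball of the eigenspace is dual to the largest $\cO$-flat quotient $L$ of $M_r$ on which $\TT^S$ acts by $\lambda$. Corollary \ref{cor:small} gives $\dim L/\varpi L\leq d$. The module $L$ surjects onto the largest $\cO$-flat quotient $L'$ of $N\otimes_{\TT,\lambda}\cO$. By Theorem \ref{thm:2}(i), $L'$ is finite over $\cO\br T$ with full support. Hence $\dim L'/\varpi L'=d$ by Theorem \ref{thm:N}.
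\end{proof}

\subsection{Lifting systems of eigenvalues}

\begin{lemma}\label{lem:allnew}
Each module $M$ listed in Proposition \ref{prop:devissage} has $\dim M\leq d+1$.
\end{lemma}

\begin{proof}
Fix a good prime $\ell_0$, and form $\TT(M)$ using $S_{\ell_0}$. Modulo a nilpotent ideal, it is a quotient of $\TT(N^{\rm new})$, which is noetherian by Theorem \ref{thm:N}. In particular its prime ideals are closed. We claim that $A:=\TT(M)/\fp$ is finite for every prime $\fp$ containing $\varpi$. Granting this, a power of the Jacobson radical of $\TT(M)$ kills $M/\varpi M$. Since $M$ is small, we get $\dim M/\varpi M\leq d$, and the lemma follows from (D3).

Let $(t,\delta)$ be as in Lemma \ref{lem:new}. It comes from a two-dimensional representation $\rho$ over an algebraic closure of the fraction field of $A$. The module $M$ is $\ell$-new for every good $\ell$, and by Chebotarev's theorem $(t,\delta)$ does not depend on $\ell$. So \eqref{eq:new} holds at some place above every good prime.

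Let $F'$ be the Galois closure of $F(\mu_p)$ over $\Q$, and let the $\gamma_i$ represent $G_F\backslash G_\Q$. Primes which split completely in $F'$ are congruent to $1$ modulo $p$. Hence \eqref{eq:new} and Chebotarev's theorem give
\[\prod_i(t^2-4\delta)(\gamma_i\sigma\gamma_i^{-1})=0\qquad\text{for all }\sigma\in G_{F'}.\]
Consider the Zariski closure of the image of $\sigma\mapsto(\rho(\gamma_i\sigma\gamma_i^{-1}))_i$. Its identity component is irreducible, so one of the factors vanishes on it. Thus the two eigenvalues of $\rho$ coincide on a subgroup of finite index in $G_F$, and their ratio is a root of unity on all of $G_F$.

The operators $S_w$ have finite order on $M$, because the levels contain $Z_0$. So the images of $T_w$ and $S_w$ in $A$ are algebraic over $\F_p$ for $w\notin S_{\ell_0}$. They lie in the finite coefficient field of $A$ and generate a dense $\F$-subalgebra. This proves the claim.
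\end{proof}

\begin{theorem}\label{thm:lift}
Assume that $B$ is a division algebra and $d\geq r$. Then $\TT$ is the reduced quotient of $\TT(\bigoplus_iM_i)$.
\end{theorem}

\begin{proof}
If $r=0$ then $M_0=N$, so assume $r>0$. We use a form of the acyclicity lemma of Peskine and Szpiro. Let $x\in\TT(\bigoplus M_i)$ kill $N$; we must show that $x$ is nilpotent. By compactness, $x$ is induced by an endomorphism of $C$. Let $C'$ be the direct limit of its iterates. This is a complex of flat modules in degrees $0,\dots,2r$, with homology $M_i[1/x]$.

Suppose $C'$ is not acyclic. Let $i$ be maximal with $H_i(C')\neq0$, and let $L$ be a nonzero finitely generated submodule of $H_i(C')$. Then $\Hom(L[i],C')\neq0$ in the derived category. So for some $j\leq2r$,
\[\Ext^{j-i}_\Lambda(L,\Lambda)\otimes_\Lambda C'_j=\Ext^{j-i}_\Lambda(L,C'_j)\neq0.\]
Therefore $\dim L\geq3d+1-2r+i\geq d+1+i$.

As $x$ kills $N$, the module $L$ is a subquotient of one of the modules in Lemma \ref{lem:allnew}. This forces $i=0$. But by strong approximation the $X_n$ have a bounded number of connected components. So $M_0$ is finite over $\cO$ and $\dim L\leq1$, a contradiction.
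\end{proof}

\subsection{Proof of the main result}

\begin{lemma}\label{lem:centre}
If $Z_0$ is small enough, then $\pi^i[\fm]=\big(\varinjlim_nH^i(X_n,\F)\big)[\fm]$.
\end{lemma}

\begin{proof}
The centre acts on the tower $(X_{U^PU_P})_{U_P}$ through
\[Z:=\A^\times/\overline{F^\times(U^P\cap\A^\times)},\]
and the $S_w$ generate a dense subgroup of $Z$. So $Z$ acts on $\pi^i[\fm]$ by a character, and the pro-$p$ group $Z_0$ acts trivially. It remains to identify $(\pi^i)^{Z_0}$ with the cohomology of the quotient tower. This is clear if $r=0$.

If $r>0$, the set of connected components of the tower is $\A^\times/\overline{F_+^\times\mathrm{Nrd}(U^P)}$, and $z\in Z$ acts on it as multiplication by $z^2$. These two groups are commensurable compact abelian $p$-adic Lie groups, so the action has finite kernel. If $Z_0$ is small, its image in $Z$ therefore permutes the components freely, which gives the assertion.
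\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Choose $Z_0$ as in Lemma \ref{lem:centre}. If $\fm$ is modular, we take $Z_0$ so small that $\fm$ defines a maximal ideal of $\TT$. Put $\overline M_i:=H_i(C/\varpi C)$. The dual of $\pi^i[\fm]$ is $\overline M_i/\fm\overline M_i$, and there is an exact sequence
\[0\to M_i/\varpi M_i\to\overline M_i\to M_{i-1}[\varpi]\to0.\]
By Corollary \ref{cor:small} and Lemma \ref{lem:serre}(i), $\overline M_i$ is small. This proves (i).

If $\fm$ is modular, then Lemma \ref{lem:serre}(i) and Theorem \ref{thm:2}(iii) give
\[\dim\overline M_r/\fm\overline M_r\geq\dim M_r/\fm M_r\geq\dim N/\fm N=d,\]
which proves (ii).

Finally, if $\pi^i[\fm]\neq0$, the exact sequence shows that $\fm$ defines a maximal ideal of $\TT(\bigoplus_jM_j)$. Under the hypotheses of (iii), it then defines a maximal ideal of $\TT$ by Theorem \ref{thm:lift}. The corresponding idempotent of $\TT$ is nonzero at some cuspidal eigensystem, so $\fm$ is modular.
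\end{proof}

\begin{thebibliography}{BHHMS}

\bibitem[AC]{AC} P.~Allen and F.~Calegari, \emph{Finiteness of unramified deformation rings}, Algebra Number Theory \textbf{8} (2014).

\bibitem[Bo]{Bo} G.~Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, arXiv:1507.05922.

\bibitem[BHHMS]{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra and B.~Schraen, \emph{Gelfand-Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. \textbf{234} (2023).

\bibitem[CE]{CE} F.~Calegari and M.~Emerton, \emph{Completed cohomology---a survey}, in Non-abelian fundamental groups and Iwasawa theory, Cambridge Univ. Press, 2012.

\bibitem[CT]{CT} A.~Caraiani and M.~Tamiozzo, \emph{On the \'etale cohomology of Hilbert modular varieties with torsion coefficients}, Compos. Math. \textbf{159} (2023).

\bibitem[Ca]{Ca} H.~Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{19} (1986).

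\bibitem[Ch]{Ch} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, Vol.~1, Cambridge Univ. Press, 2014.

\bibitem[DPS1]{DPS1} G.~Dospinescu, V.~Pa\v{s}k\=unas and B.~Schraen, \emph{Gelfand-Kirillov dimension and the $p$-adic Jacquet-Langlands correspondence}, J. Reine Angew. Math. \textbf{801} (2023).

\bibitem[DPS2]{DPS2} G.~Dospinescu, V.~Pa\v{s}k\=unas and B.~Schraen, \emph{Infinitesimal characters in arithmetic families}, Selecta Math. \textbf{31} (2025).

\bibitem[DL]{DL} A.~Dotto and B.~V.~Le Hung, \emph{Gelfand-Kirillov dimension and mod $p$ cohomology for inner forms of $\GL_2$}, arXiv:2604.15164.

\bibitem[DLLM]{DLLM} A.~Dotto, D.~Le, B.~V.~Le Hung and S.~Morra, \emph{A note on finite length for $\GL_2$}, arXiv:2611.20896.

\bibitem[Em]{Em} M.~Emerton, \emph{$p$-adic families of modular forms}, S\'eminaire Bourbaki, Ast\'erisque \textbf{339} (2011).

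\bibitem[EP]{EP} M.~Emerton and V.~Pa\v{s}k\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. \textbf{7} (2020).

\bibitem[GN]{GN} T.~Gee and J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[GK]{GK} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019).

\bibitem[Ha]{Ha} G.~Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $\GL_2$}, Invent. Math. \textbf{89} (1987).

\bibitem[HW]{HW} Y.~Hu and H.~Wang, \emph{On some mod $p$ representations of quaternion algebra over $\Q_p$}, Compos. Math. \textbf{160} (2024); arXiv:2201.01464.

\bibitem[NT]{NT} J.~Newton and J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. \textbf{25} (2023).

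\bibitem[OA]{OA} OpenAI, \emph{The dimension of the two-adic Hecke algebra at odd level}, preprint, 2026, github.com/openai/math.

\bibitem[Pan1]{Pan1} L.~Pan, \emph{The Fontaine-Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[Pan2]{Pan2} L.~Pan, \emph{Completed cohomology of Hilbert modular varieties below middle degree}, arXiv:2609.27310.

\bibitem[Pa]{Pa} V.~Pa\v{s}k\=unas, \emph{On some consequences of a theorem of J.~Ludwig}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[PQ]{PQ} V.~Pa\v{s}k\=unas and J.~Quast, \emph{Infinitesimal characters and Lafforgue's pseudocharacters}, arXiv:2505.03544.

\bibitem[PT]{PT} V.~Pa\v{s}k\=unas and S.-N.~Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[Ra]{Ra} M.~Rapoport, \emph{Compactifications de l'espace de modules de Hilbert-Blumenthal}, Compos. Math. \textbf{36} (1978).

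\bibitem[ST]{ST} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. \textbf{153} (2003).

\bibitem[Sk]{Sk} C.~Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. \textbf{14} (2009).

\bibitem[So1]{So1} R.~Sorgdrager, \emph{Gelfand-Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

\bibitem[So2]{So2} R.~Sorgdrager, \emph{Gelfand-Kirillov dimensions and the $p$-adic Langlands program}, PhD thesis, 2026.

\bibitem[Ta]{Ta} R.~Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. \textbf{98} (1989).

\bibitem[TX]{TX} Y.~Tian and L.~Xiao, \emph{On Goren-Oort stratification for quaternionic Shimura varieties}, Compos. Math. \textbf{152} (2016).

\bibitem[Ve]{Ve} O.~Venjakob, \emph{On the structure theory of the Iwasawa algebra of a $p$-adic Lie group}, J. Eur. Math. Soc. \textbf{4} (2002).

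\bibitem[Zh]{Zh} J.~Zhao, \emph{Ramified tori and Gelfand-Kirillov dimension of mod $p$ representations}, with an appendix by Y.~Hu, arXiv:2611.04350.

\end{thebibliography}

\end{document}
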